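\documentclass[11pt]{amsart}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\def\di{\partial}
\def\dibar{\overline\partial}
\def\bs{\backslash}
\def\e{\epsilon}

\numberwithin{equation}{section}

\begin{document}
\title[Propagation of the Oka property]
{Propagation of the Oka property from curves in projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a projective manifold is Oka as soon as it is dominable
by $\C^n$ at the points of one curve with ample normal bundle.
If the curve is connected and its components are rational, one point
suffices; such a curve lies on every smooth quintic threefold.
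We also show that the dominable points of any complex manifold form
its largest open Oka subset, and that this subset is locally Stein.
\end{abstract}
\maketitle

\section{Introduction}
A complex manifold $Y$ of dimension $n$ is {\em dominable at a point}
$y$ if there is a holomorphic map $\Phi\colon\C^n\to Y$ with
$\Phi(0)=y$ and $d\Phi_0$ invertible. We write $\cD(Y)$ for the open
set of all such points, and call $Y$ {\em dominable} if
$\cD(Y)\ne\emptyset$. The manifold is {\em Oka} if holomorphic maps
to $Y$ from neighborhoods of compact convex sets in Euclidean spaces
can be approximated on these sets by entire maps. By Forstneri\v c's
theorems \cite{FCAP}, \cite{Fext}, maps from Stein manifolds to such
a $Y$ obey the Oka principle with approximation and with interpolation
on subvarieties. The relation of this property to dominability is
raised at the end of \cite{Fext}. Our main result says that, for a
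projective manifold, the Oka property is decided on a single curve.

By an {\em ample curve} in a complex manifold we shall mean a nonempty
compact one dimensional local complete intersection with ample normal
bundle. It may be singular, reducible or nonreduced. Any
one dimensional complete intersection of ample divisors is an example.

\begin{theorem}
\label{t1}
Let $X$ be a connected projective manifold. If $X$ is dominable at
every point of some ample curve, then $X$ is an Oka manifold.
\end{theorem}

The following conditions were already known to imply the Oka property
of a connected complex manifold $Y$:
\begin{itemize}
\item[---] every point has a Zariski open Oka neighborhood
(Kusakabe \cite{Ku});
\item[---] $\cD(Y)=Y$ (An, Du, Guo, Wang and Xie \cite{ADGWX}, who
build on the proof in \cite{OAI} that K3 surfaces are Oka);
\item[---] $Y\bs\cD(Y)$ has zero $(2n-1)$-dimensional Hausdorff
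measure \cite{ADGWX}.
\end{itemize}
Each of them requires flexibility at almost every point of $Y$, while
theorem \ref{t1} requires it only on a set of complex dimension one.
Dominability alone does not suffice for open manifolds. If $G$ is the
Green function of a H\'enon map with an attracting fixed point, then
the domain $\{G<1\}$ (see \cite{Fo}) contains a copy of $\C^2$, but it
carries a nonconstant bounded plurisubharmonic function and so is
not Oka.

The proof rests on a description of $\cD(Y)$ which is valid on every
complex manifold. A holomorphic map $\C^n\to Y$ is {\em nondegenerate}
if it has rank $n$ somewhere.

\begin{theorem}
\label{t2}
Let $Y$ be a complex manifold.
\begin{itemize}
\item[(i)] $\cD(Y)$ is Oka. It contains every open Oka subset of $Y$
and the image of every nondegenerate map $\C^n\to Y$.
\item[(ii)] If $\Omega\subset\C$ is a closed disc or annulus and
$f\colon\Omega\to Y$ is holomorphic with $f(b\Omega)\subset\cD(Y)$,
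then $f(\Omega)\subset\cD(Y)$. In particular, $\cD(Y)$ is locally
Stein in $Y$.
\end{itemize}
\end{theorem}

Together these theorems reduce the Oka property to a condition on a
set of {\em real} dimension one.

\begin{corollary}
\label{c1}
The following properties of a connected projective manifold $X$ of
positive dimension are equivalent:
\begin{enumerate}
\item[(a)] $X$ is Oka;
\item[(b)] some ample curve in $X$ has an open Oka neighborhood;
\item[(c)] $X$ is dominable at every point of some ample curve;
\item[(d)] $X$ is dominable at every point of a nonempty finite graph
$\Gamma$ which lies in a smooth connected ample curve $C$ and cuts
$C$ into discs and annuli.
\end{enumerate}
\end{corollary}

Along certain curves dominability spreads from a single point.
Fix a hermitian metric on $Y$. We shall say that an entire curve
$f\colon\C\to Y$ with relatively compact image is of {\em polynomial
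type} if there are constants $A,C>0$ and a holomorphic frame
$e_1,\ldots,e_n$ of $f^*TY$ such that $|f'(t)|\le C(1+|t|)^A$ and
\begin{equation}
\label{frame}
	C^{-1}(1+|t|)^{-A}|\eta|\le \Big|\sum_j \eta_je_j(t)\Big|
	\le C(1+|t|)^{A}|\eta|,\qquad t\in\C,\ \eta\in\C^n.
\end{equation}
An irreducible compact curve of geometric genus one in $Y$ will be
called {\em flat} if the pull-back of $TY$ to its normalization is
semistable of degree zero. This holds, for instance, for an immersed
elliptic curve whose normal bundle is a sum of line bundles of
degree zero.

\begin{theorem}
\label{t3}
If a rational curve, a flat elliptic curve, or an entire curve of
polynomial type in a complex manifold $Y$ meets $\cD(Y)$, then it is
contained in $\cD(Y)$.
\end{theorem}

\begin{corollary}
\label{c2}
Let $C$ be a connected ample curve in a connected projective manifold
$X$, and assume that each irreducible component of $C$ is rational or
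flat elliptic. If $X$ is dominable at one point of $C$, then $X$
is Oka.
\end{corollary}

In \S 6 we apply this to every smooth quintic threefold
(corollary \ref{quintic}), and we give a class of projective manifolds
for which dominability at an unspecified point already implies the Oka
property (corollary \ref{divisor}). We do not know whether this
implication holds for all projective manifolds, and in this respect
our results fall short of the natural goal.

In \S 2 we extend families of discs and annuli whose boundaries lie
in $\cD(Y)$. The method of attaching arcs and then filling in discs is
due to Alarc\'on and Forstneri\v c \cite{AF}, and arguments which
propagate a local approximation property from the boundary of a disc
appear in \cite{OAI} and \cite{ADGWX}. Theorem \ref{t2} is obtained in
\S 3 by running this argument inside a suitable open subset of $Y$.
Theorem \ref{t1} is proved in \S 4 by comparing the $L^2$ extension
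theorem with a finiteness argument that goes back to Hartshorne
\cite{Ha2}. Theorem \ref{t3} is proved in \S 5.

\section{Extending families of discs and annuli}
A map is holomorphic on a compact set if it is holomorphic in some
open neighborhood of that set. We write $\Delta_r=\{|t|<r\}\subset\C$
and $\Delta=\Delta_1$.

Following \cite{ADGWX}, we say that $Y$ has the {\em local
approximation property} (LAP) at $x\in Y$ if there are a neighborhood
$V$ of $x$, numbers $\tau>0$ and $R_\nu\to\infty$, and holomorphic
maps
$$
	h_{j,\nu}\colon V\times\Delta_{R_\nu}\to Y,\qquad
	h_{j,\nu}(y,0)=y \qquad (j=1,\ldots,n),
$$
which converge locally uniformly on $V\times\Delta_\tau$ to maps $h_j$
such that the vectors $\di_th_j(x,0)$ form a basis of $T_xY$.
We shall use the following results (Proposition 2.2 and Theorems 1.3,
1.4 and 1.9 in \cite{ADGWX}).

\begin{theorem}
\label{LAP}
A complex manifold $Y$ has {\rm LAP} at every point of $\cD(Y)$, and
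it is Oka if and only if $\cD(Y)=Y$. If every point of $Y$ has a
connected neighborhood in which {\rm LAP} holds outside a proper closed
analytic subset, then $Y$ is Oka.
\end{theorem}

A {\em chart spray} over a holomorphic map $f\colon S\to Y$ is a
holomorphic map $F\colon S\times\Delta_r^n\to Y$ such that
$F(\cdotp,0)=f$ and $(z,v)\mapsto(z,F(z,v))$ is biholomorphic onto its
image. If $S$ is the product of an open subset of $\C$ and a polydisc,
chart sprays exist over every relatively compact part of $S$
(Lemma 2.3 in \cite{ADGWX} and the remark following it). We also need
a standard gluing lemma; in this form it follows from Lemmas 2.4 and
2.5 in \cite{ADGWX} and the Cauchy estimates.

\begin{lemma}
\label{gluing}
Let $A,B\subset\C$ be bounded open sets with
$\overline{A\bs B}\cap\overline{B\bs A}=\emptyset$, let $P$ be an open
polydisc, and let $F_A$ be a chart spray defined near
$\overline A\times\overline P\times\overline{\Delta}{}^n_r$.
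If a holomorphic map $F_B\colon B\times P\times\Delta_r^n\to Y$ is
sufficiently close to $F_A$ uniformly on
$(A\cap B)\times P\times\Delta_r^n$, then there is a holomorphic map
$(A\cup B)\times P\to Y$ which is as close as desired to
$F_A(\cdotp,\cdotp,0)$ on $A\times P$.
\end{lemma}

Call an open set $V\subset Y$ {\em liftable} if there are holomorphic
maps $\lambda\colon V\to\C^n$ and $\Phi\colon\C^n\to Y$ such that
$\Phi\circ\lambda$ is the identity on $V$. Each point of $\cD(Y)$ has
a liftable neighborhood.

\begin{lemma}
\label{extension}
Let $\Omega$ be $\overline\Delta$ or an annulus $\{r\le|t|\le1\}$,
let $P$ be a closed polydisc, and let $F\colon\Omega\times P\to Y$ be
holomorphic. Assume that for each $\zeta\in b\Delta$ the set
$F(\{\zeta\}\times P)$ lies in a liftable open set. Then for every
$R>1$ the map $F$ can be approximated, uniformly on $\Omega\times P$,
by holomorphic maps $(\Omega\cup\{1\le|t|\le R\})\times P\to Y$.
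\end{lemma}

\begin{proof}
Divide $b\Delta$ by equally spaced points $\zeta_1,\ldots,\zeta_m$
$(m\ge3)$ into closed arcs $\alpha_j$ from $\zeta_j$ to $\zeta_{j+1}$,
so short that $F(\alpha_j\times P)$ lies in a liftable set $V_j$.
Let $\gamma_j$ be the segment $[\zeta_j,R\zeta_j]$, and set
$$
	\beta_j=\gamma_j\cup\alpha_j\cup\gamma_{j+1},\qquad
	S_j=\{s\zeta\colon \zeta\in\alpha_j,\ 1\le s\le R\},
$$
with indices taken modulo $m$. Let $K_0=\Omega\cup\bigcup_j\gamma_j$
and $K_j=K_{j-1}\cup S_j$.

The retraction $K_0\to\Omega$ which collapses each $\gamma_j$ to
$\zeta_j$ is continuous, and holomorphic in the interior of $K_0$.
By Mergelyan's theorem it is a uniform limit of rational functions
$h$ without poles on $K_0$. For a good approximation the map
$F_0(t,p)=F(h(t),p)$ is holomorphic on $K_0\times P$, is close to $F$
on $\Omega\times P$, and sends $\beta_i\times P$ into $V_i$ for all $i$.

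Suppose that $F_{j-1}$ is holomorphic on $K_{j-1}\times P$ and sends
each $\beta_i\times P$ into $V_i$. We shall approximate it on
$K_{j-1}\times P$ by a map $F_j$ holomorphic on $K_j\times P$. A close
enough approximation again sends $\beta_i\times P$ into $V_i$, so the
lemma follows in $m$ steps.

Measure distances in $\C^*$ by the maximum of the differences of
$\log|t|$ and of $\arg t$. Let $A$ and $B$ be the open
$\e$-neighborhoods of $K_{j-1}$ and $S_j$, where $A$ includes the
origin if $\Omega$ is the disc. In a logarithmic coordinate in which
$S_j=[0,a]\times[0,b]$ we have, for small $\e>0$,
$$
	B=(-\e,a+\e)\times(-\e,b+\e),\qquad
	B\bs A=[\e,a+\e)\times[\e,b-\e].
$$
Since $A\subset\{\log|t|<a+\e\}$, the sets $A\bs B$ and $B\bs A$ have
disjoint closures. The set $E=\overline{A\cap B}$ is a thin
neighborhood of the arc $\beta_j$ and has connected complement in $\C$.

Choose a chart spray $F_A$ over $F_{j-1}$ near $K_{j-1}\times P$.
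Take $\e$ and $\rho>0$ small, and an open polydisc $P'$ slightly
larger than $P$, so that $F_A$ is defined near
$\overline A\times\overline{P'}\times\overline{\Delta}{}^n_\rho$ and
maps the polynomially convex set
$E\times\overline{P'}\times\overline{\Delta}{}^n_\rho$ into $V_j$.
Let $\lambda,\Phi$ be the maps associated to $V_j$. Approximate
$\lambda\circ F_A$ on this set by a polynomial map $G$, and put
$F_B=\Phi\circ G$. Lemma \ref{gluing} now provides $F_j$.
\end{proof}

For a holomorphic family $F(t,q)$ of curves in $Y$ we denote by
$$
	J_a(q)=\di_tF(a,q)\in T_{F(a,q)}Y
$$
the map from the parameter space to the total space of $TY$. It is a
submersion at $q_0$ exactly when the derivatives of $F$ in the
parameters at $q_0$, which are sections of $F(\cdotp,q_0)^*TY$,
realize all $1$-jets at $a$.

\begin{lemma}
\label{families}
Let $\Omega$ be a closed disc, a closed annulus, or the set
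$\{|t|\ge\rho\}$ with $\rho>0$. Let $\Omega'$ be an open neighborhood
of $\Omega$, $Q$ an open ball in $\C^N$, and
$F\colon\Omega'\times Q\to Y$ a holomorphic map. Assume that
$F(b\Omega\times\{q_0\})\subset\cD(Y)$ and that $J_a$ is a submersion
at $q_0$, where $a\in{\rm Int}\,\Omega$ and $q_0\in Q$.
Then $Y$ has {\rm LAP} at $x=F(a,q_0)$.
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is centered at $0$. Shrink $Q$ around
$q_0$ so that $J_a$ is a submersion on $Q$ and each set
$F(\{\zeta\}\times Q)$, $\zeta\in b\Omega$, lies in a liftable set.
The image $J_a(Q)$ meets $T_xY$ in a nonempty open set, so there are
$q_1,\ldots,q_n\in Q$ such that the vectors $J_a(q_j)$ form a basis of
$T_xY$. Since $F(a,\cdotp)$ is a submersion, there is a closed
$n$-dimensional polydisc $P_j\subset Q$, lying in an affine subspace
and centered at $q_j$, on which $F(a,\cdotp)$ is biholomorphic.

Fix $j$. Lemma \ref{extension} gives maps $F_\nu$ which converge to
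$F$ uniformly on compact subsets of $\Omega\times P_j$ and are
holomorphic on $\overline\Delta_\nu\times P_j$ if $\Omega$ is a disc,
and on $\{1/\nu\le|t|\le\nu\}\times P_j$ otherwise. For an annulus we
apply the lemma to one boundary circle and then, after an inversion,
to the other. For $\{|t|\ge\rho\}$ we apply it to the inner circle of
$\{\rho\le|t|\le\nu\}$.

For large $\nu$ the maps $F_\nu(a,\cdotp)$ have inverses $\sigma_\nu$
on a neighborhood $V$ of $x$ independent of $\nu$, and $\sigma_\nu$
converges to the inverse of $F(a,\cdotp)|_{P_j}$. Define
$h_{j,\nu}(y,s)$ to be $F_\nu(a+s,\sigma_\nu(y))$ in the case of a
disc, and $F_\nu(ae^s,\sigma_\nu(y))$ in the other two cases. These
maps are defined for $|s|<R_\nu$ with $R_\nu\to\infty$, and they
converge for $s$ near $0$. The initial velocity of the limit at $x$
is $J_a(q_j)$ or $aJ_a(q_j)$, respectively. This is LAP at $x$.
\end{proof}

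\section{Proof of theorem \ref{t2}}
Call a holomorphic map $f\colon\Omega\to Y$ {\em admissible} if
$\Omega$ is a closed disc or annulus and $f(b\Omega)\subset\cD(Y)$.
Let $W$ be the union of the images of all admissible maps. Constant
maps show that $\cD(Y)\subset W$. We shall prove that $W$ is an open
Oka subset of $Y$.

\smallskip
\textit{Step 1: $W$ is open.}
Given an admissible $f$, choose a chart spray $S$ over $f$ near
$\Omega$ and set
\begin{equation}
\label{sprayfamily}
	F(t,q)=S(t,v+tw),\qquad q=(v,w)\in\C^n\times\C^n.
\end{equation}
For small $q$ the map $F(\cdotp,q)$ is admissible. The points
$F(t,(v,0))$ fill a neighborhood of $f(t)$, and this neighborhood is
contained in $W$.

\textit{Step 2: $W$ contains the image of every nondegenerate map
$\Phi\colon\C^n\to Y$.}
The critical set $Z$ of $\Phi$ is a hypersurface or is empty, and
$\Phi(\C^n\bs Z)\subset\cD(Y)$. Every point of $\C^n$ is the center of
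an affine disc whose boundary avoids $Z$, and the restriction of
$\Phi$ to this disc is admissible. It follows that $\cD(W)=\cD(Y)$.

\textit{Step 3: $W$ is Oka.}
Let $f$ be admissible and $a\in{\rm Int}\,\Omega$. By Step 1 the
family \eqref{sprayfamily} takes values in $W$ for $t$ near $\Omega$
and $q$ near $0$. By Step 2 we have $f(b\Omega)\subset\cD(W)$.
The derivatives of $F$ in $q$ at $0$ are the sections
$\di_vS(t,0)(v+tw)$, and they realize all $1$-jets at $a$.
Lemma \ref{families}, applied to the manifold $W$, shows that $W$ has
LAP at $f(a)$. It also has LAP at the points of
$f(b\Omega)\subset\cD(W)$. Hence $W$ has LAP everywhere, and it is Oka
by theorem \ref{LAP}.
\smallskip

Theorem \ref{LAP} and Step 2 now give $W=\cD(W)=\cD(Y)$. If
$U\subset Y$ is open and Oka, then $U=\cD(U)\subset\cD(Y)$. This
proves (i) and the first assertion of (ii). The intersection of
$\cD(Y)$ with a coordinate ball therefore satisfies the continuity
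principle, so it is pseudoconvex and hence Stein. \qed

\section{Proof of theorem \ref{t1}}
For $n=\dim X=1$ the curve is all of $X$ and theorem \ref{LAP}
applies, so let $n\ge2$. Fix the third tensor power $L$ of a very
ample line bundle on $X$. The main step is the following.

\begin{proposition}
\label{pmain}
If $U$ is a connected component of $\cD(X)$ and $U\ne X$, then the
space $H^0(U,K_X\otimes L^n)$ is infinite dimensional.
\end{proposition}

\begin{proof}
Choose $y\in U$ and $x\in X\bs U$. Sections of $L$ realize arbitrary
$1$-jets at $x$ and $y$ simultaneously, and those vanishing at both
points have no other common zero. By Bertini's theorem there is a
section $s=(s_1,\ldots,s_{n-1})$ of $L^{\oplus(n-1)}$, transverse to
the zero section, whose zero set is a smooth connected curve $A$
through $x$ and $y$.

\textit{Step 1: sections on $A\cap U$.}
The compact set $T=A\bs U$ is not totally disconnected. Otherwise $x$
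would lie in an analytic disc in $A$ whose boundary avoids $T$.
By theorem \ref{t2} (ii) this disc would lie in $\cD(X)$, hence in
$U$, although $x\notin U$.

Thus $T$ contains a continuum with more than one point. Passing to a
subcontinuum, we obtain one, $\gamma$, in a coordinate disc
$D\subset A$ with $y\notin\overline D$. Let $A'$ be the component of
$A\bs\gamma$ which contains $A\bs D$. The ring domain $A'\cap D$ has
finite modulus, so $A'$ is biholomorphic to the interior of a compact
bordered Riemann surface. It therefore carries a nonconstant bounded
holomorphic function $\varphi$, which we extend by zero to the other
components of $A\bs\gamma$.

By adjunction $(K_X\otimes L^n)|_A=K_A\otimes L|_A$, and this bundle
has a nonzero holomorphic section $\sigma$ by the Riemann-Roch
theorem. The sections $\varphi^k\sigma$ $(k\ge1)$ are holomorphic and
bounded on $A\cap U$, and their germs at $y$ are linearly independent.

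\textit{Step 2: extension to $U$.}
Choose a divisor $H\in|L|$ with $y\notin H$. By theorem \ref{t2} the
set $M=U\bs H$ is locally Stein in the Stein manifold $X\bs H$, so it
is Stein by the theorem of Docquier and Grauert \cite{DG}. Give $L$ a
hermitian metric with curvature form $\omega>0$, and scale $s$ so that
$|s|\le e^{-1}$ on $X$. Since $i\di\dibar\log|s|^2\ge-\omega$, we have
$$
	i\Theta(L^n)+(n-1)\,i\di\dibar\log|s|^2\ \ge\ \omega
	=\frac{\langle i\Theta(L^{\oplus(n-1)})s,s\rangle}{|s|^2}.
$$
These are the hypotheses of the Ohsawa-Takegoshi-Manivel theorem
(\cite{OT}; Theorem 4.1 in \cite{De}, with $\alpha=1$). It states that
every holomorphic section $g$ of $K_X\otimes L^n$ on $A\cap M$ with
$\int_{A\cap M}|g|^2|\Lambda^{n-1}ds|^{-2}<\infty$ extends to a
holomorphic section $G$ on $M$ such that
$$
	\int_M \frac{|G|^2}{|s|^{2(n-1)}(\log|s|)^2}\;\omega^n<\infty .
$$
It applies to $g=\varphi^k\sigma$, because $g$ is bounded and $s$ is
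transverse along the compact curve $A$. The denominator is bounded
above, so $G$ is square integrable and extends holomorphically across
$H\cap U$. The extensions of the sections $\varphi^k\sigma$ are
linearly independent.
\end{proof}

Now let $C\subset\cD(X)$ be an ample curve. Replacing $C$ by a
connected component, we may assume that it lies in one component $U$
of $\cD(X)$. Let $I$ be the ideal sheaf of $C$, $N$ its normal bundle,
and $E=K_X\otimes L^n$. As $C$ is a local complete intersection,
$I^k/I^{k+1}=S^kN^*$, and $C$ has an invertible dualizing sheaf
$\omega_C$. By Serre duality
$$
	H^0(C,S^kN^*\otimes E)\cong
	H^1(C,S^kN\otimes E^*\otimes\omega_C)^*.
$$
These spaces are finite dimensional, and they vanish for $k\ge k_0$
since $N$ is ample \cite{Ha1}. Hence a section of $I^{k_0}E$ over $U$
belongs to $I^kE$ for every $k$. It then vanishes near $C$, and so on
the connected set $U$. It follows that
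$$
	\dim H^0(U,E)\le\sum_{k<k_0}\dim H^0(C,S^kN^*\otimes E)<\infty.
$$
Proposition \ref{pmain} gives $U=X$, and $X$ is Oka by theorem
\ref{LAP}. \qed

\begin{proof}[Proof of corollary \ref{c1}]
Property (a) implies the others, since $X$ contains smooth connected
complete intersection curves and these can be triangulated.
The implication (b)$\Rightarrow$(c) is part of theorem \ref{t2} (i),
and (c)$\Rightarrow$(a) is theorem \ref{t1}. Assume (d), and let $V$
be a component of $C\bs\Gamma$. Since $bV\subset\Gamma\subset\cD(X)$,
the set $V\bs\cD(X)$ is compact. After uniformizing $V$ we see that
this set lies in the interior of a closed disc or annulus in $V$, and
theorem \ref{t2} (ii) shows that it is empty. Thus $C\subset\cD(X)$,
which is (c).
\end{proof}

\section{Proof of theorem \ref{t3}}
If a map $\PP^1\to Y$ meets $\cD(Y)$, it sends a small closed disc into
$\cD(Y)$, and theorem \ref{t2} (ii) applies to the complementary disc.

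Let $g\colon\C/\Lambda\to Y$ be the normalization of a flat elliptic
curve. By Atiyah's classification \cite{At}, $g^*TY$ is a direct sum
of bundles each of which is the tensor product of a line bundle of
degree zero and a bundle defined by a unipotent representation of
$\Lambda$. Hence $g^*TY$ is defined by a representation of $\Lambda$
whose eigenvalues have modulus one. The associated flat frame on $\C$
satisfies \eqref{frame}, and the lift of $g$ to $\C$ has bounded
derivative. This lift is thus of polynomial type.

It remains to consider an entire curve $f$ of polynomial type which
meets $\cD(Y)$. After an affine change of variable we have
$f(\overline\Delta_2)\subset\cD(Y)$. The idea is to deform $f$ by
sections with a pole of high order at $0$. Their decay at infinity
makes the deformation exist on the whole exterior of a disc, and
lemma \ref{families} disposes of the pole.

\smallskip
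\textit{Step 1: the equation for nearby curves.}
Cover the closure of $f(\C)$ by finitely many holomorphic charts
$\phi_i$. Choose smooth functions $\chi_i$, compactly supported in
these charts, whose sum is $1$ near this closure. For $y'$ near $y$ set
$$
	\lambda_i(y,y')=d\phi_i(y)^{-1}\bigl(\phi_i(y')-\phi_i(y)\bigr)
	\in T_yY,\qquad
	\lambda(y,y')=\sum_i\chi_i(y)\lambda_i(y,y').
$$
The map $\lambda(y,\cdotp)$ is holomorphic, and its differential at
$y$ is the identity. For $y\in f(\C)$ it has a holomorphic inverse
$\varepsilon_y$ on a ball in $T_yY$ of radius independent of $y$.
Moreover, $\lambda_i=\lambda+O(|\lambda|^2)$ uniformly for
$y\in{\rm supp}\,\chi_i$.

Let $\xi$ be a small $C^1$ section of $f^*TY$ and put
$F(t)=\varepsilon_{f(t)}(\xi(t))$, so that $\xi=\lambda(f,F)$.
Since $f$ and the $\lambda_i$ are holomorphic, $F$ is holomorphic if
and only if
\begin{equation}
\label{CR}
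	\frac{\di\xi}{\di\bar t}=\sum_i
	\frac{\di(\chi_i\circ f)}{\di\bar t}\;
	\lambda_i\bigl(f,\varepsilon_f(\xi)\bigr).
\end{equation}
The right hand side is holomorphic in $\xi$. It is
$O(|f'|\,|\xi|^2)$, because $\sum_i\di(\chi_i\circ f)/\di\bar t=0$.

Fix an integer $m\ge4A+3$, and on $\{|t|\ge1\}$ write
$\xi=t^{-m}\sum_j\theta_je_j$. Then \eqref{CR} takes the form
$\di\theta/\di\bar t=R(t,\theta)$. By \eqref{frame} and the bound on
$f'$, the map $R$ is defined on a ball $|\theta|<c$ independent of
$t$, it is smooth in $t$ and holomorphic in $\theta$, and
\begin{equation}
\label{decay}
	|R(t,\theta)|\le C'|t|^{4A-m}|\theta|^2\le C'|t|^{-3}|\theta|^2.
\end{equation}

\textit{Step 2: a family of solutions.}
Let $\mathcal B$ be the Banach space of bounded continuous maps
$\{|t|\ge1\}\to\C^n$. With $\mu$ denoting Lebesgue measure, set
$$
	T(\theta)(t)=\frac1\pi\int_{|z|\ge1}
	\frac{R(z,\theta(z))}{t-z}\,d\mu(z).
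$$
The integrals $\int_{|z|\ge1}|z|^{-3}|t-z|^{-1}d\mu(z)$ are bounded
uniformly in $t$. By \eqref{decay}, $T$ is a holomorphic map from a
ball in $\mathcal B$ to $\mathcal B$ with
$\|T(\theta)\|=O(\|\theta\|^2)$. The implicit function theorem gives,
for $q=(v,w)$ in a small ball $Q\subset\C^n\times\C^n$ about $0$, a
solution $\theta_q\in\mathcal B$ of
$$
	\theta_q=v+w/t+T(\theta_q).
$$
It depends holomorphically on $q$, and $\theta_q=v+w/t+O(|q|^2)$ in
$\mathcal B$. The Cauchy transform of a bounded function is locally
H\"older continuous, and that of a H\"older function is $C^1$.
Therefore $\theta_q$ is $C^1$ on $\{|t|>1\}$ and solves
$\di\theta_q/\di\bar t=R(t,\theta_q)$ there. Consequently
$$
	F(t,q)=\varepsilon_{f(t)}\Bigl(t^{-m}\sum_j\theta_{q,j}(t)e_j(t)\Bigr)
$$
is holomorphic on $\{|t|>1\}\times Q$, and $F(\cdotp,0)=f$.
After shrinking $Q$ it has the following properties.
\begin{itemize}
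\item[(i)] $F(t,q)\in\cD(Y)$ for $3/2\le|t|\le2$ and $q\in Q$.
\item[(ii)] $F(t,\cdotp)$ is a submersion on $Q$ for every $t$, since
$\di_v\theta_q(t)={\rm Id}+O(|q|)$ uniformly in $t$.
\item[(iii)] $J_a$ is a submersion at $q=0$ whenever $|a|>1$, since
the derivatives of $F$ in $q$ at $0$ are the sections
$t^{-m}\sum_j(v_j+w_j/t)e_j(t)$.
\end{itemize}

\textit{Step 3: conclusion.}
Put $Z=\{|t|>2\}\times Q$ and $W=\cD(Y)\cup F(Z)$. The set $W$ is open
by (ii), and $\cD(Y)\subset\cD(W)$ by theorem \ref{t2} (i). Let
$\Sigma\subset Z$ be the set of points $(a,q)$ such that $J_a$ is not
a submersion at $q$. It is a closed analytic subset, nowhere dense by
(iii). Apply lemma \ref{families} to the manifold $W$, with
$\Omega=\{|t|\ge2\}$ and $\Omega'=\{|t|>3/2\}$. By (i) it shows that
$W$ has LAP at every point of $F(Z\bs\Sigma)$.

Near any point of $Z$ the submersion $F$ is, in suitable coordinates,
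a projection $V\times V'\to V$ of polydiscs. Choose $z\in V'$ such
that $V\times\{z\}\not\subset\Sigma$. Then $W$ has LAP at all points
of $V$ outside the proper analytic subset
$\{x\in V\colon(x,z)\in\Sigma\}$. By theorem \ref{LAP} the manifold
$W$ is Oka, so $W\subset\cD(Y)$. In particular
$f(\C)\subset\cD(Y)$. \qed

\begin{proof}[Proof of corollary \ref{c2}]
By theorem \ref{t3}, a component of $C$ which meets $\cD(X)$ lies in
$\cD(X)$. As $C$ is connected, we get $C\subset\cD(X)$, and
theorem \ref{t1} applies.
\end{proof}

\section{Applications to Calabi-Yau hypersurfaces}
If a plane in $\PP^{n+1}$ meets a smooth hypersurface $X$ in a curve,
this curve is a connected complete intersection in $X$ with normal
bundle $\mathcal O(1)^{\oplus(n-1)}$. It is therefore an ample curve,
however singular it may be. This is the reason for allowing singular
and nonreduced curves in theorem \ref{t1}.

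\begin{corollary}
\label{quintic}
Every smooth quintic threefold $X\subset\PP^4$ has a plane section $C$
all of whose components are rational. For any such $C$ and any point
$x\in C$, the manifold $X$ is Oka if and only if it is dominable at $x$.
\end{corollary}

\begin{proof}
A general quintic threefold has an irreducible rational plane section,
namely a plane quintic with six nodes (Vainsencher \cite{Va}).
Write $X$ as the special fiber of a one parameter family of quintics
whose general member has such a section. After a base change the
corresponding planes converge to a plane $\Pi$. By the Lefschetz
theorem the degree of every surface in $X$ is divisible by $5$, so
$\Pi\not\subset X$. Thus $C=\Pi\cap X$ is a flat limit of rational
curves, and its components are rational. The second assertion follows
from corollary \ref{c2} and theorem \ref{LAP}.
\end{proof}

When the curves of corollary \ref{c2} sweep out a big divisor, the
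location of the dominable point does not matter.

\begin{corollary}
\label{divisor}
Let $X$ be a connected projective manifold with pseudoeffective
canonical bundle, and let $S\subset X$ be a big effective divisor.
Assume that the points of a dense subset of $S$ lie on connected ample
curves whose components are rational or flat elliptic. Then $X$ is Oka
if and only if it is dominable.
\end{corollary}

\begin{proof}
Let $\pi\colon X'\to X$ be a log resolution of $S$ which is an
isomorphism over $X\bs S$, and let $S'$ be the reduced preimage of
$S$. For a small rational $\e>0$ the divisor $K_{X'}+S'$ is the sum of
$\pi^*(K_X+\e S)$ and an effective divisor, so it is big. Thus
$X\bs S$ is of logarithmic general type, and it admits no
nondegenerate map from $\C^n$ (Carlson and Griffiths \cite{CG}, Sakai
\cite{Sa}). A nondegenerate map $\C^n\to X$ must therefore meet $S$.
By theorem \ref{t2} (i) its image lies in $\cD(X)$, so the open set
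$\cD(X)$ meets $S$ and hence one of the given curves. Now apply
corollary \ref{c2}. The converse is contained in theorem \ref{LAP}.
\end{proof}

For example, corollary \ref{divisor} applies to every smooth
hypersurface of degree $n+2$ in $\PP^{n+1}$ which has a hyperplane
section $S$ that is a cone. Indeed, a general plane in that hyperplane
through the vertex meets the hypersurface in a union of lines.

\smallskip
\noindent \textbf{A concluding remark.}
Wu and Zhou \cite{WZ} have shown that Campana's specialness and the
Oka property for one dimensional sources do not characterize Oka
manifolds among projective ones. Dominability, studied for surfaces in
\cite{BL} and \cite{FL}, remains a candidate. Our results describe
what a dominable projective manifold $X$ that is not Oka would have to
look like. The set $\cD(X)$ would be a proper, locally Stein, Oka
subset containing no ample curve, and each of its components would
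carry infinitely many independent sections of one algebraic line
bundle. No rational curve, flat elliptic curve or entire curve of
polynomial type could join $\cD(X)$ to its complement. To exclude such
manifolds among those with trivial canonical bundle, it would suffice
to find an entire curve of polynomial type through any given point and
any given nonempty open set. We have not been able to do this.

\end{document}
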